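# Nearly optimal rates for the reliability of probability forecasts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Probability forecasts are judged reliable when the announced probabilities agree with the observed frequencies. We study how closely this agreement can be achieved over $T$ forecasts when nothing is assumed about the events. We show that the minimax cumulative absolute calibration error lies between $T^{0.5785}$ and $T^{0.5906}$ for large $T$; the best published exponents are $0.5438$ and $0.6630$. For the reliability component of the Brier score we obtain the bounds $T^{0.2371}$ and $T^{2/7+o(1)}$, so the familiar rate $T^{1/3}$ is not optimal. The upper bounds use the expected maximum of a randomly perturbed profile. The lower bounds use a self-avoiding walk. The two constructions meet in a sharp inequality for the records of an arbitrary random sequence.

## 1. Introduction

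Weather services, banks and hospitals check their probability forecasts with reliability diagrams, which plot the relative frequency of an event against the probability announced for it. The events are usually dependent in ways that the evaluator cannot model. Lai, Gross and Shen (2011) showed that martingale theory still gives valid inference in this situation. In particular, each point of a diagram with a fixed number of bins estimates an average of the actual conditional probabilities at the usual square-root rate. A basic question remains: with the same freedom from assumptions, how close to the diagonal can the whole diagram be kept?

Let $\hat p_t$ be the forecast of the indicator $Y_t$, $1\le t\le T$. Let $N(z)$ be the number of times that $z$ is announced, and let $S(z)$ be the sum of $Y_t-z$ over those times. The two standard measures of unreliability are

$$K_1=\sum_z|S(z)|,\qquad K_2=\sum_z S(z)^2/N(z),\tag{1.1}$$

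summed over the announced values. Here $K_1/T$ is the mean absolute distance of the diagram from the diagonal, and $K_2/T$ is the reliability term in Murphy's (1973) decomposition of the Brier score. Let $V_i(T)$ be the smallest value of $EK_i$ that a randomized forecaster can guarantee, however the events are generated.

Foster and Vohra (1998) discovered that $V_i(T)=o(T)$. Their work gives $V_1=O(T^{2/3})$; see Hart (2022). Qiao and Valiant (2021) raised the elementary lower bound $T^{1/2}$ to $T^{0.528}$ by introducing a sign-preservation game. Dagan et al. (2025) raised it to $T^{0.54389}$ and showed that the exponent $2/3$ can be lowered. Zhang (2026) made that improvement computationally efficient, and Dai and Fishelson (2026) obtained the explicit exponent $0.66295$.

For $V_2$, the known upper bound is $T^{1/3}$ up to logarithms; see Foster and Hart (2023), Fishelson et al. (2025) and Luo, Senapati and Sharan (2025). The best lower bound we know of is $T^{0.0877}$, which follows from $K_1^2\le TK_2$.

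This paper improves all four bounds.

| | Earlier range for the exponent | Range proved here |
|---|---|---|
| $V_1$ | $[0.5438,\ 0.6630]$ | $[0.5785,\ 0.5906]$ |
| $V_2$ | $[0.0877,\ 1/3]$ | $[0.2371,\ 2/7]$ |

The first gap shrinks about tenfold and the second about fivefold. We do not determine the exponents exactly.

Section 2 sets up the minimax problem. Section 3 introduces the perturbed maximum and proves a sharp record inequality (Theorem 1). It then describes a forecasting rule that attains both upper bounds (Theorem 2) and the walk behind the lower bounds (Theorem 3). Theorems 2 and 3 are proved in Section 4. Section 5 relates the method to sign preservation, and Section 6 contains concluding remarks.

## 2. Reliability scores and the associated minimax problem

In round $t$ the forecaster chooses $\hat p_t\in[0,1]$ and Nature simultaneously chooses $Y_t\in\{0,1\}$. Both know $T$, may randomize, and may use all earlier forecasts and outcomes. We write $p_t$ for the conditional probability that $Y_t=1$. Throughout, $T$ is large and $c,C$ denote positive constants that may change from line to line. Three standard facts will be used.

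First, pooling groups of rounds cannot increase $\sum|S|$ or $\sum S^2/N$, where $S$ is the sum of $Y_t-\hat p_t$ over a group and $N$ is its size. We may therefore split the groups in (1.1) to get upper bounds and pool them to get lower bounds. For upper bounds we may also allow forecasts outside $[0,1]$, since moving a group's common forecast to the nearest point of $[0,1]$ reduces its $|S|$.

Second, the game is finite when the forecasts are restricted to a finite set. By the minimax theorem it then suffices to do well against each known mixed strategy of Nature. For upper bounds we may thus assume that the forecaster sees $p_t$ before choosing $\hat p_t$ [Hart (2022)]. This applies to any fixed linear combination of $K_1$ and $K_2$.

Third, suppose that each round is assigned, before $Y_t$ is seen, to one of at most $T$ classes. Put $\Lambda=3\log T$. By the Azuma–Hoeffding inequality and a union bound, outside an event of probability $O(T^{-3})$ we have

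$$\Big|\sum(Y_t-p_t)\Big|\le\sqrt{\Lambda j}\tag{2.1}$$

for every class and every time interval. The sum is over the $j$ rounds of that class in that interval.

## 3. A new approach to sequential calibration

A positive error $S(z)$ can be cancelled by announcing $z$ when $p_t<z$. It is permanent only if all later $p_t$ stay above $z$. Qiao and Valiant (2021) recognized that calibration therefore depends on how well one can predict the side on which a sequence will remain.

To formalize this, call $X_1,\dots,X_\nu\in\{1,\dots,n\}$ a *site sequence* for a filtration $(\mathcal G_k)$ if $E\nu<\infty$, the event $\{\nu\ge k\}$ is in $\mathcal G_k$, and $X_k$ is $\mathcal G_k$-measurable on that event. For $k\le\nu$, define the record events and their conditional probabilities by

$$E_k^\pm=\{\pm(X_j-X_k)>0\text{ for all }k<j\le\nu\},\qquad P_k^\pm=P(E_k^\pm\mid\mathcal G_k).$$

### 3.1. Perturbed maxima and a record inequality

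A *wall* is a vector of heights $\ell_0,\dots,\ell_{n+1}$, all initially zero. Only columns $1,\dots,n$ are ever raised. Let $B_0=0$, and let $(B_1,\dots,B_{n+1})$ be a centered random vector with a density. Put $G_y=\ell_y-B_y$ and define

$$\Phi=E\max_yG_y,\qquad a_x=E\Big(G_x-\max_{y<x}G_y\Big)^+,\qquad b_x=E\Big(G_x-\max_{y>x}G_y\Big)^+.$$

These expectations are over $B$ only. Perturbed maxima have been used in sequential decision theory since Hannan (1957). Our use of them rests on the quantities $a_x$ and $b_x$.

The value of $a_x$ depends only on columns $y\le x$, and that of $b_x$ only on columns $y\ge x$. Telescoping the running maximum from either end gives

$$\sum_{x=1}^na_x\le\Phi,\qquad\sum_{x=1}^nb_x\le\Phi.\tag{3.1}$$

Writing a prime for the derivative in $\ell_x$, we also have

$$a_x'=P\Big(G_x>\max_{y<x}G_y\Big),\quad b_x'=P\Big(G_x>\max_{y>x}G_y\Big),\quad\Phi'=P\Big(G_x>\max_{y\ne x}G_y\Big).\tag{3.2}$$

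**Theorem 1.** (i) *Every site sequence satisfies*

$$E\sum_{k\le\nu}P_k^+P_k^-\le8\sqrt n.$$

(ii) *For every large $n$ there is a site sequence for which the left side is at least $c\sqrt n$.*

*Proof of* (i). Let $B$ be a random walk whose increments have density $e^{-|z|}/2$. By Doob's inequality, $\Phi\le4\sqrt n$ initially. Independence of the increments gives $\Phi'=a_x'b_x'$. An increment $\xi$ satisfies $E(z+\xi)^+\ge P(z+\xi>0)$ for all $z$, so $a_x\ge a_x'$ and $b_x\ge b_x'$. Hence

$$(a_xb_x)'\ge2\Phi'.\tag{3.3}$$

At step $k$, raise column $x=X_k$ as little as possible so that $a_xb_x\ge P_k^+P_k^-$. Call the resulting values $a(k)$ and $b(k)$. By (3.3), $\Phi$ grows by at most $P_k^+P_k^-/2$.

On $E_k^+$ the value of $a_x$ never changes again, and steps with this property occupy distinct sites. The same holds for $b_x$ and $E_k^-$. Applying (3.1) to the final wall gives

$$\sum_k\big\{a(k)1_{E_k^+}+b(k)1_{E_k^-}\big\}\le8\sqrt n+\sum_kP_k^+P_k^-.$$

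The left side has expectation $E\sum_k\{a(k)P_k^++b(k)P_k^-\}\ge2E\sum_kP_k^+P_k^-$. ∎

Part (ii) is proved in Section 3.4.

### 3.2. Fractional Brownian perturbations

Negatively correlated increments make the initial value of $\Phi$ smaller, but destroy the identity $\Phi'=a_x'b_x'$. Hypercontractivity supplies a substitute. We use it in the following form [Nelson (1973), Neveu (1976)]. If $U$ and $V$ are jointly Gaussian vectors, and every linear function of $U$ has correlation at most $\rho$ with every linear function of $V$, then

$$P(U\in A,\ V\in A')\le\{P(U\in A)P(V\in A')\}^{1/(1+\rho)}.\tag{3.4}$$

**Lemma 1.** *Let $B$ be standard fractional Brownian motion with index $H\in(0,1/2]$, sampled at the integers, and let $\beta=\tan^2(\pi H/2)$. Initially $\Phi\le Cn^H$.*

*Let $w\ge1/T$ and $0<\delta\le w$, and suppose that $\min(a_x,b_x)<w$ or $w\ge1$. If $\ell_x$ is raised until one of $a_x,b_x$ has increased by $\delta$, then $\Phi$ increases by at most $C\delta w^\beta\sqrt{\log T}$. The constants depend only on $H$.*

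*Proof.* The first assertion follows from self-similarity. If $w\ge1$, the second follows from $\Phi'\le a_x'$. Assume from now on that $\min(a_x,b_x)<w$.

We first show, by the method of Helson and Szegő (1960), that linear functions of past and of future increments have correlation at most $\rho=\cos\pi H$. Let $f$ and $g$ be step functions with compact supports in $(-\infty,0]$ and $[0,\infty)$. The spectral representation gives

$$\operatorname{Cov}\Big(\int f\,dB,\int g\,dB\Big)=c_H\int F(\xi)|\xi|^{1-2H}d\xi,\qquad F(\xi)=\iint f(s)g(t)e^{i\xi(t-s)}ds\,dt.$$

The function $F$ is entire and is $O(|\xi|^{-2})$ in the closed upper half-plane. Hence $\int F(\xi)(-i\xi)^{1-2H}d\xi=0$.

On the real line, $(-i\xi)^{1-2H}=|\xi|^{1-2H}e^{\mp i\varphi}$ with $\varphi=\pi/2-\pi H$. We may therefore insert the factor $1-e^{\mp i\varphi}\cos\varphi$ in the covariance integral. This factor has modulus $\sin\varphi=\rho$, so the Cauchy–Schwarz inequality gives the correlation bound.

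Since $\beta=(1-\rho)/(1+\rho)$, formulas (3.2) and (3.4) yield

$$\Phi'\le(a_x'b_x')^{1/(1+\rho)}\le\max(a_x',b_x')\,\min(a_x',b_x')^\beta.\tag{3.5}$$

Given $B_0,\dots,B_{x-1}$, the variable $Z=G_x-\max_{y<x}G_y$ is normal with variance $\sigma^2\ge1-\rho^2$. If its mean is below $-\sigma\sqrt{2\log T}$, then $P(Z>0)\le1/T$. Otherwise the usual bound on the normal hazard rate gives $P(Z>\sigma/\sqrt{\log T})\ge cP(Z>0)$. Averaging over the conditioning, we obtain

$$a_x'\le Ca_x\sqrt{\log T}+1/T,$$

and the same bound holds for $b_x$. While $\ell_x$ is being raised, $\min(a_x,b_x)\le2w$, and so $\min(a_x',b_x')\le Cw\sqrt{\log T}$. Integrating (3.5) completes the proof. ∎

### 3.3. A forecasting rule

Let $H_*=0.44206\ldots$ be the unique root in $(0,1/2)$ of $\cos\pi H=H/(2+H)$, and put

$$\theta_*=\frac{1+H_*}{2+H_*}=0.5905\ldots.$$

For $H=H_*$ we have $1/(1+\beta)=\theta_*$.

The following rule sees $p_t$. Like the rule of Dagan et al. (2025), it works at several resolutions and gives priority to cancelling old errors. It differs in letting walls choose both the resolution and the sign of a new error. It also cancels realized errors, including their random part.

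*Cells and accounts.* Let $n_0$ and $n_1$ be the smallest powers of two that are at least $T^{2/7}$ and $T^{1-\theta_*}$, respectively. The *levels* are $n=n_0,2n_0,4n_0,\dots,n_1$. Cell $x$ of level $n$ is $[(x-1)/n,x/n)$, the last cell being closed. It has a *lower account* with value $(x-2)/n$ and an *upper account* with value $(x+1)/n$. There are at most $4n_1$ accounts.

Each round is posted to one account, and that account's value $z$ is announced. An account has a warm-up balance and a main balance, which are the sums of $Y_t-z$ over the postings of each kind.

*Walls.* Each level has three walls with $n$ columns. Cell $x$ uses column $x$ of wall number $x \bmod 3$. The walls of level $n$ are perturbed as in Lemma 1, with

$$w=(n^{2+H}/T)^{1/(1+\beta)},\qquad\delta=w/n^2.\tag{3.6}$$

We choose $H\in\{1/2,H_*\}$ at each level to minimize $n^H/w$. The minimum is

$$M_n=\min\{T^{1/2}n^{-3/4},\ T^{\theta_*}n^{-1}\}.\tag{3.7}$$

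*The rule.* Put $m=\lceil T^{1/8}\rceil$. In each round use the first applicable step below, breaking ties by a fixed ordering of the accounts.

1. **Warm-up.** Consider the accounts whose cells lie in the level-$n_0$ cell containing $p_t$. If some have not finished warming up, post to the warm-up balance of the first of these. A warm-up finishes after its $j$th posting if $j\ge m$ and the squared balance is at most $j/m$, or if $j=m^3$.

2. **Correction.** Post to the main balance of an account, of any level $n$ and value $z$, if that balance exceeds $1$ and $p_t\le z-1/n$, or if it is below $-1$ and $p_t\ge z+1/n$.

3. **Placement.** Take the coarsest level at which the cell $x$ containing $p_t$ has $\min(a_x,b_x)<w$, or level $n_1$ if there is none. Raise its column until $a_x$ or $b_x$ has increased by $\delta$. Post to the main balance of the lower account if $a_x$ has done so, and to that of the upper account otherwise.

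The warm-up is needed only for $K_2$. It prevents many rarely used accounts from contributing a constant each.

**Theorem 2.** *There is a randomized forecaster, using only past forecasts and outcomes, such that against every strategy of Nature*

$$EK_1\le CT^{\theta_*}\log^3T\qquad\text{and}\qquad EK_2\le CT^{2/7}\log^3T.$$

### 3.4. A self-avoiding walk and lower bounds

Place independent fair signs $\eta_x$, called arrows, at the integers, with $+$ pointing right. A particle moves one site at a time. It passes through any site whose arrow opposes its motion. At a site whose arrow agrees with its motion it *stops*, resets the arrow by a fair coin, and leaves in the new direction of that arrow.

The particle enters $\{1,\dots,n\}$ from a randomly chosen side, and the walk ends when it leaves this set. This is a form of the lattice "true" self-avoiding walk of Tóth and Werner (1998). We condition the walk to stop at least once in the middle third of the sites. Let $X_1,\dots,X_\nu$ be its stops from the first such stop onward. The filtration records all the arrows.

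At a stop at $x$, let $\omega_j^+=\eta_{x+j}$ and $\omega_j^-=-\eta_{x-j}$ for $j\ge1$. For sign sequences $\omega,\omega'$, write $W_j,W_j'$ for their partial sums. Define

$$\psi(\omega)=P(W_j'\ge W_j\text{ for all }j\le n\mid\omega),$$

where $\omega'$ consists of independent fair signs. The next lemma adapts the Ray–Knight representation and the stationarity of such walks [Tóth (1995), Tóth and Werner (1998)].

**Lemma 2.** (i) *Put a mirror just beyond site $n$. Send the particle on $k$ trips to the right from $x\in\{0,\dots,n\}$, each ending on its return to $x$. Let $\omega_j$ be the initial arrow at $x+j$. There are independent fair signs $\omega_j'$, independent of $\omega$, such that the final arrow at $x+j$ is $\omega_j'$ and the number of crossings from $x+j$ to $x+j+1$ is*

$$Z_j=k+(W_j'-W_j)/2.$$

*This holds for $1\le j\le n-x$, up to and including the first zero of $Z_j$. In particular, $P^\pm\ge\psi(\omega^\pm)/2$ at every stop.*

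(ii) *For $x$ in the middle third and any measurable $F\ge0$,*

$$E\sum_{k:X_k=x}F(\omega^-,\omega^+)\ge c\sqrt n\,\bar F,$$

*where $\bar F$ is the mean of $F$ under independent fair signs.*

*Proof.* (i) Give each site its own sequence of coins. Suppose the particle reaches a site with arrow $\eta$ from the left. Before it next leaves that site to the left, it stops there exactly once. If the coin is $\xi$, checking the four cases shows that it leaves the site to the right $1+(\xi-\eta)/2$ times in the meantime. In particular, all trips are finite.

Summing over the $Z_{j-1}\ge1$ arrivals from the left gives $Z_j=Z_{j-1}+(\omega_j'-\omega_j)/2$, where $\omega_j'$ is coin number $Z_{j-1}$ at $x+j$. That number is determined by the earlier sites, so $\omega_j'$ is a fresh fair sign. Where $\omega_j'$ is left undefined, choose it independently.

For the last assertion, take $k=1$. The event $E^+$ occurs if the current coin is $+$ and the ensuing trip crosses beyond $n$. The event $E^-$ is symmetric.

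(ii) Condition on the arrows outside $\{1,\dots,n\}$, which never change. The state at a stop consists of the position and the other $n-1$ arrows. Let $\mathsf P$ be the substochastic transition matrix.

A state has exactly one predecessor by a $+$ coin if some arrow to its left is $+$, and none otherwise. The predecessor is located at the nearest such arrow. The symmetric statement holds for a $-$ coin. Thus the counting measure $\pi$ satisfies $\pi-\pi\mathsf P=\iota$, where

$$\iota=\tfrac121\{\text{all arrows to the left are }-\}+\tfrac121\{\text{all arrows to the right are }+\}.$$

Since $n$ consecutive $+$ coins force an exit, $\mathsf P^k\to0$, and so $\pi=\sum_{k\ge0}\iota\mathsf P^k$.

The first stop of the unconditioned walk has law $2^{-n}\iota$. Each state is therefore visited $2^{-n}$ times on average, and the sum in (ii) has unconditional mean $\bar F/2$. By (i) with $x=0$ and $k=1$, reaching the middle third requires a symmetric lazy random walk to stay nonnegative for about $n/3$ steps. This has probability at most $C/\sqrt n$, and dividing by it proves (ii). ∎

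*Proof of Theorem 1*(ii). Under fair signs, $E\psi\ge c/\sqrt n$. Apply Lemma 2 with $F=\psi(\omega^-)\psi(\omega^+)/4$ and sum over the middle third. ∎

Nature will hold $p_t$ fixed for a while at each stop where both $\psi(\omega^-)$ and $\psi(\omega^+)$ are unusually large. This gives the following.

**Theorem 3.** *As $T\to\infty$, we have $V_1(T)\ge T^{\theta_1-o(1)}$ and $V_2(T)\ge T^{\theta_2-o(1)}$, where*

$$\theta_1=\frac{4\pi-1}{7\pi-2}=0.5785\ldots,\qquad\theta_2=\frac{2\pi-1}{9\pi-6}=0.2371\ldots.$$

## 4. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* By Section 2 it suffices to analyze the rule of Section 3.3. The minimax theorem is then applied to $K_1/T^{\theta_*}+K_2/T^{2/7}$.

We use (2.1) with one class for each balance. The exceptional event is negligible because $K_1,K_2\le T$. Every posting changes a balance by at most 2.

Suppose an account has warm-up balance $s^\circ$ from $N^\circ$ postings and main balance $s$ from $N$ postings. Main postings occur only after the warm-up has finished. Hence the account contributes at most

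$$|s^\circ|+|s|\ \text{ to }K_1,\qquad 2(s^\circ)^2/N^\circ+2s^2/(m+N)\ \text{ to }K_2.\tag{4.1}$$

*Warm-up balances.* In a warm-up posting, $|p_t-z|\le D:=2/n_0$. Note that $Dm^2\to0$. Let $s_j$ be the balance after $\min(j,N^\circ)$ postings.

For $m\le j<N^\circ$ we have $|s_j|>\sqrt{j/m}\ge1$. The sign of $s_j$ therefore cannot change in this range, and $|s_j|\le\operatorname{sgn}(s_m)s_j+2$ for all $j\ge m$. Optional stopping gives

$$E|s_j|\le A:=\sqrt m+2+2D\,EN^\circ\qquad(j\ge m).$$

By Markov's inequality, $P(N^\circ>j)\le A\sqrt{m/j}$ for $j\ge m$. Summing up to $m^3$ gives $EN^\circ\le m+2Am^2$. Substituting this into the definition of $A$ shows that $A\le C\sqrt m$. The warm-ups thus contribute at most $Cn_1\sqrt m\le C\sqrt T$ to $EK_1$.

By (2.1), $|s^\circ|\le C\sqrt{\Lambda N^\circ}$. A finished warm-up therefore has

$$(s^\circ)^2/N^\circ\le1/m+C\sqrt\Lambda\,|s^\circ|\,m^{-3/2},$$

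and the right side has mean at most $C\sqrt\Lambda/m$. At most $n_0$ warm-ups have been started but not finished, and each contributes at most $C\Lambda$. Since $1-\theta_*-1/8<2/7$, the total contribution to $EK_2$ is at most

$$C\Lambda(n_1/m+n_0)\le C\Lambda T^{2/7}.$$

*Main balances.* Call an account *open* if its final main balance has $|s|>1$. By (4.1), the other main balances contribute at most $4n_1$ to $K_1$ and $8n_1/m$ to $K_2$. Both amounts are within the required bounds.

Consider an open account of level $n$, cell $x$ and value $z$, with $s>1$. The case $s<-1$ is symmetric, with $b$ in place of $a$. Let $t_0$ be the last round that began with this balance at most 1. A correction cannot take the balance from at most 1 to above 1, so round $t_0$ was a placement to this account. Because corrections have priority,

$$\text{every placement after round }t_0\text{ has }p_t>z-1/n.\tag{4.2}$$

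Let $j$ be the number of postings to the account from round $t_0$ on. For a lower account, let $k$ be the number of placements among them. For an upper account, let $k=0$. These $k$ postings have $p_t-z\le2/n$, and the other $j-k$ have $p_t-z\le-1/n$. By (2.1),

$$s\le1+(3k-j)/n+\sqrt{\Lambda j}.$$

Since $k\le j\le N$, it follows that

$$|s|\le Cn(\Lambda+k/n^2),\qquad s^2/N\le C(\Lambda+k/n^2).\tag{4.3}$$

It remains to bound the sum of the $k$'s and the number of open accounts. By Lemma 1 and (3.6), every wall of level $n$ ends with

$$\Phi\le C(n^H+T\delta w^\beta)\sqrt\Lambda\le CwM_n\sqrt\Lambda.\tag{4.4}$$

Raising a column to the left of $x$ in the same wall requires $p_t\le(x-3)/n\le z-1/n$. By (4.2) this does not happen from round $t_0$ on. The final value of $a_x$ is therefore at least $k\delta$. By (3.1) and (4.4), the sum of $k/n^2$ over the open accounts of level $n$ is at most $CM_n\sqrt\Lambda$.

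If $n>n_0$, let $x'$ be the cell of level $n/2$ that contains cell $x$. The placement in round $t_0$ passed over that level. So $a_{x'}$ was then at least the threshold $w$ of level $n/2$. Raising a column to its left requires $p_t\le2(x'-3)/n\le z-1/n$, which (4.2) again excludes. Thus $a_{x'}$ is still at least that threshold at the end.

Each $x'$ arises from at most four accounts. By (3.1) and (4.4), level $n$ therefore has at most $CM_{n/2}\sqrt\Lambda\le CM_n\sqrt\Lambda$ open accounts. The same bound holds for $n=n_0$, because $2n_0\le CM_{n_0}$.

By (4.3), the open accounts of level $n$ contribute at most $CnM_n\Lambda^{3/2}$ to $K_1$ and $CM_n\Lambda^{3/2}$ to $K_2$. By (3.7), $nM_n\le T^{\theta_*}$ and $M_n\le T^{1/2}n_0^{-3/4}\le T^{2/7}$. Summing over the $O(\log T)$ levels completes the proof. ∎

The proof of Theorem 3 needs two more lemmas. The first converts a site sequence into a strategy for Nature. Its statement about $V_1$ is a variant of the reductions of Qiao and Valiant (2021) and Dagan et al. (2025). For $V_2$ we must also prevent the forecaster from diluting an error by enlarging its denominator.

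**Lemma 3.** *Suppose a site sequence has $\nu\le\bar\nu$, $E\nu\ge1$, and $P_k^\pm\ge u$ for all $k\le\nu$. If $T\ge\bar\nu n^2\log^3T$, then*

$$V_1(T)\ge c\,u\,n\,E\nu.$$

*If, in addition, no site is ever repeated, then $V_2(T)\ge c\,u\,E\nu/\log^3T$.*

*Proof.* Take $\lambda=0$ for the first assertion and $\lambda=1/(n\log^3T)$ for the second. Divide $[0,1]$ into $20n$ equal bins, indexed in order so that bins $1,\dots,n$ cover $[0.5,0.55)$. Let $N_y$ be the running number of forecasts in bin $y$, and let $S_y$ be the corresponding sum of $Y_t-\hat p_t$. Put

$$e_y^\pm=(\pm S_y-\lambda N_y)^+,\qquad e_y=e_y^++e_y^-.$$

Since $S^2/N\ge4\lambda(|S|-\lambda N)$, at time $T$ we have

$$K_1\ge\sum_ye_y,\qquad K_2\ge4\lambda\sum_ye_y.\tag{4.5}$$

*Nature's strategy.* Nature secretly samples the site sequence and plays one epoch for each term. In epoch $k$ it sets $p_t$ equal to the midpoint of bin $x=X_k$.

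A forecast in bin $y\ne x$ is at distance at least $d_y=|y-x|/(40n)\ge2\lambda$ from $p_t$. Put $f_y=e_y^+$ for $y<x$ and $f_y=e_y^-$ for $y>x$. By Jensen's inequality, each $f_y$ is a submartingale during the epoch, even conditionally on the whole site sequence.

Let $A_k^+$ and $A_k^-$ accumulate, over the epoch, the expected increments of $\sum_{y<x}f_y$ and $\sum_{y>x}f_y$ given the past and the current forecast. The epoch is *completed* as soon as

$$|S_x|\ge2n\qquad\text{or}\qquad A_k^++A_k^-\ge n.$$

It may have length zero. If time $T$ is reached, the current epoch is cut off and later ones have length zero. Let $\tau\le T$ be the total length of the epochs. After time $\tau$, Nature tosses one fair coin and repeats its outcome until time $T$.

*Duration of the epochs.* During an epoch, a forecast in bin $x$ increases $S_x^2$ in expectation by at least $p_t(1-p_t)-1/10>1/8$. The expected number of such rounds is therefore at most $8(2n+1)^2$.

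Let $j_y$ be the number of forecasts in bin $y\ne x$ during the epoch, and let $\Delta$ denote change over the epoch. Suppose $y<x$; the other case is symmetric. By (2.1),

$$\Delta S_y\ge d_yj_y/2-\Lambda/(2d_y).$$

The quantity $g_y=2f_y-e_y=e_y^+-e_y^-$ consequently satisfies $\Delta g_y\ge-\Lambda/d_y$. Also $|S_y-g_y|\le\lambda N_y$. Combining these facts with $d_y\ge1/(40n)$ gives

$$j_y\le80n(\Delta g_y+\Lambda/d_y)+4\lambda N_y(\tau)/d_y.\tag{4.6}$$

We sum (4.6) over bins and epochs, using

$$\sum_{y\ne x}\Delta g_y=2\sum_{y\ne x}\Delta f_y+\Delta e_x-\Delta\sum_ye_y.$$

The first term on the right has mean at most $2(n+2)$, and the second is at most $2n+1$. The third telescopes over the epochs to a nonpositive number. Moreover, $\sum_{y\ne x}1/d_y\le Cn\log T$.

When $\lambda>0$ the sites are distinct. For fixed $y$, the sum of $1/d_y$ over the epochs is then also at most $Cn\log T$. The last terms in (4.6) therefore add up to at most $C\lambda n\tau\log T\le\tau/2$. The exceptional event in (2.1) contributes $o(1)$ to the expectations. Hence

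$$E\tau\le Cn^2\log^2T\;E\nu.\tag{4.7}$$

*Error created.* Let $\Gamma_k^\pm\ge0$ be $A_k^\pm$ plus the value of $e_{X_k}^\pm$ at the end of epoch $k$. A completed epoch has $\Gamma_k^++\Gamma_k^-\ge n-\lambda N_{X_k}(\tau)$.

By (4.7), the expected number of uncompleted epochs is at most $\bar\nu E\tau/T\le CE\nu/\log T$. Also $E\sum_k\lambda N_{X_k}(\tau)\le\lambda E\tau\le CnE\nu/\log T$. Therefore

$$E\sum_k(\Gamma_k^++\Gamma_k^-)\ge nE\nu/2.\tag{4.8}$$

*Error preserved.* Condition on the site sequence. For a bin $y\le n$, let $k(y)$ be the last epoch with $X_k\le y$, or 0 if there is none. The mean of $e_y^+(\tau)$ equals its mean at the end of epoch $k(y)$ plus its nonnegative expected increments in all later epochs.

On $E_k^+$ we have $k(X_k)=k$, and $k(y)<k$ for every $y<X_k$. Summing over $y$ gives

$$E\sum_{y\le n}e_y^+(\tau)\ge E\sum_k1_{E_k^+}\Gamma_k^+\ge u\,E\sum_k\Gamma_k^+.$$

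The last step holds because $\Gamma_k^+$ is a function of $X_1,\dots,X_k$ and of randomness independent of the sequence and its filtration. The same bound holds for $\sum_{y\ge1}e_y^-(\tau)$ and $\Gamma_k^-$.

A final run of ones does not decrease the first of these two sums, and a final run of zeros does not decrease the second. With (4.8), this gives $E\sum_ye_y(T)\ge unE\nu/4$. Now apply (4.5). ∎

The second lemma finds many sign sequences for which $\psi$ is large. Mallein and Miłoś (2018) study the typical size of such conditional survival probabilities; here we need atypical values.

**Lemma 4.** *There is $I_1\in[1/(2\pi),1/4]$ such that the following holds for both pairs*

$$(I,\alpha)=\Big(I_1,\ \tfrac12-I_1\Big)\qquad\text{and}\qquad(I,\alpha)=\Big(\tfrac14,\ \tfrac{\pi-1}{3\pi-2}\Big).$$

*For every $\varepsilon>0$ and all large $n$ there is a set $\mathcal A$ of sign sequences with these properties, where probabilities refer to independent fair signs.*

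(a) *$P(\mathcal A)\ge n^{-I-\varepsilon}$.*

(b) *On $\mathcal A$, we have $\psi\ge n^{-\alpha-\varepsilon}$ and $|W_j|\le\sqrt j\log n$ for all $j\le n$.*

(c) *For $j\le n$, the probability that the first $j$ signs agree with those of some member of $\mathcal A$ is at most $C_\varepsilon j^{-I}$.*

*Proof.* We first study one block in the Brownian limit. For independent standard Brownian motions $W,W'$ and a large integer $\kappa$, let

$$\mathcal E=\{W_t'-W_t\ge-1\text{ for }t\le\kappa-1,\ \ W_{\kappa-1}'-W_{\kappa-1}\ge\sqrt\kappa\},\qquad r=P(\mathcal E\mid W).$$

Put $b=1/2-1/(2\pi)$. We claim that, as $\kappa\to\infty$,

$$Er\asymp\kappa^{-1/2},\qquad Er^2\asymp\kappa^{-3/4},\qquad\frac{E[r\log(1/r)]}{Er}\le(b+o(1))\log\kappa.\tag{4.9}$$

The first estimate follows from the reflection principle.

For the second, $Er^2$ is the probability that $\mathcal E$ holds for two independent copies of $W'$ with the same $W$. The two differences have correlation $1/2$. As in Bramson and Griffeath (1991), their path constraints confine a planar Brownian motion to a wedge of angle $2\pi/3$. From a fixed interior point of a wedge of angle $\gamma$, the survival probability to time $t$ is of order $t^{-\pi/(2\gamma)}$ [Spitzer (1958), Bañuelos and Smits (1997)].

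The two endpoint constraints jointly have probability bounded below. All the constraints are increasing in the increments of $-W$ and of the copies of $W'$. By Harris's inequality, the endpoint constraints therefore cost only a constant factor.

For the third estimate, let $Q=P(\cdot\mid\mathcal E)$, $U=(W'-W)/\sqrt2$ and $h=1/\sqrt2$. Let $\varphi_t$ be the $N(0,t)$ density. By reflection, the $Q$-density of $U_t+h$ at $y>0$ is proportional to

$$\{\varphi_t(y-h)-\varphi_t(y+h)\}\;P\big(|U_{\kappa-1-t}-h-\sqrt{\kappa/2}|\le y\big).$$

Put $y=z\sqrt t$, with $\log\kappa\le t\le\kappa/\log\kappa$. After multiplication by $\sqrt{t\kappa}$, this expression converges to a positive multiple of $z^2e^{-z^2/2}$ and is dominated by $Cz^2e^{-z^2/4}$. Hence $E_QU_t\sim2\sqrt{2t/\pi}$ uniformly in this range. Since $W'+W$ is independent of $U$, we get $E_QW_t\sim-2\sqrt{t/\pi}$.

Now let

$$F=-\frac1{2\sqrt\pi}\int_{\log\kappa}^{\kappa/\log\kappa}t^{-3/2}W_t\,dt.$$

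Then $E_QF\sim\pi^{-1}\log\kappa$. Under $P$, the variable $F$ is centered normal with variance $\sim\pi^{-1}\log\kappa$. The $Q$-law of $W$ has density $r/Er$, so the variational inequality for relative entropy gives

$$E_Q\log(r/Er)\ge E_QF-\log Ee^F=\{1/(2\pi)+o(1)\}\log\kappa.$$

This proves (4.9).

*Two kinds of blocks.* By Markov's inequality, $r\ge\kappa^{-b-o(1)}$ with $Q$-probability at least $c/\log\kappa$. Splitting this range of $r$ into $O(\log\kappa)$ dyadic intervals gives $\alpha_1\in[0,b+o(1)]$ with

$$P(r>\kappa^{-\alpha_1})\ge\kappa^{-I_1-o(1)},\qquad I_1=\tfrac12-\alpha_1.$$

Splitting $Er^2$ in the same way gives $\alpha_2\in[0,1]$ with

$$P(r>\kappa^{-\alpha_2})\ge\kappa^{-I_2-o(1)},\qquad I_2=\tfrac34-2\alpha_2.$$

Pass to a subsequence of $\kappa$ along which these exponents converge, and use the same symbols for the limits. Comparing the first display with $Er^2$ shows that $\alpha_1\ge1/4$. Comparing the second with $Er$ shows that $\alpha_2\le1/4$. In particular, $I_1\in[1/(2\pi),1/4]$.

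Write $\alpha_1=1/4+v_1$ and $\alpha_2=1/4-v_2$. The segment joining $(I_1,\alpha_1)$ to $(I_2,\alpha_2)$ meets the line $I=1/4$ at

$$\alpha=\frac14+\frac{v_1v_2}{v_1+2v_2}\le\frac{\pi-1}{3\pi-2},$$

where $0/0=0$. The inequality holds because the expression is nondecreasing in $v_1\le b-1/4$ and in $v_2\le1/4$. It therefore suffices to prove (a)–(c) for every point $(I,\alpha)$ of this segment.

*Joining the blocks.* Fix $\kappa$ in the subsequence so large that

$$P(r>\kappa^{-\alpha_l-\varepsilon/2})>\kappa^{-I_l-\varepsilon/2},\qquad l=1,2.\tag{4.10}$$

Return to sign sequences, and let block $i\ge0$ consist of the indices in $(\kappa^i,\kappa^{i+1}]$. Consider the event that the increment of $W'-W$ from the start of this block stays at least $-\kappa^{i/2}$ and ends at $\kappa^{(i+1)/2}$ or more. Let $r_i$ be its conditional probability given $\omega$. It depends only on block $i$.

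By Donsker's theorem, applied with several copies of $W'$, all moments of $r_i$ converge to those of $r$. Thus $r_i$ converges in distribution to $r$, and (4.10) holds for $r_i$ when $i$ is large.

Assign a type $l\in\{1,2\}$ to each block so that the sum of $(I_l,\alpha_l)$ over the first $i$ blocks is $i(I,\alpha)+O(1)$. For large $i$, choose a set $\mathcal A_i$ of configurations of block $i$ on which $r_i>\kappa^{-\alpha_l-\varepsilon/2}$ and for which

$$\kappa^{-I_l-\varepsilon/2}\le P(\mathcal A_i)\le\kappa^{-I_l}.$$

This is possible because the probability of a single configuration tends to zero. For the finitely many remaining $i$, let $\mathcal A_i$ contain only the all-minus configuration, for which $r_i>0$.

Let $\mathcal A$ consist of the sequences that have $\omega_1=-1$, belong to $\mathcal A_i$ for each $i<\lceil\log_\kappa n\rceil$, and satisfy $|W_j|\le\sqrt j\log n$ for $j\le n$. The last condition fails with probability smaller than any power of $n$. Properties (a) and (c) follow from independence of the blocks.

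If $\omega_1'=1$ and all the block events occur, then $W'-W$ stays nonnegative. So $\psi\ge\frac12\prod_ir_i$ on $\mathcal A$, which gives (b). ∎

*Proof of Theorem 3.* Take either pair $(I,\alpha)$ from Lemma 4, and fix a small $\varepsilon>0$. Call a stop of the walk *good* if it lies in the middle third and both $\omega^-$ and $\omega^+$ belong to $\mathcal A$. At a good stop,

$$P^\pm\ge u:=n^{-\alpha-\varepsilon}/2.$$

Deleting other stops from the sequence can only increase these probabilities. Let $J_x$ be the number of good stops at a site $x$ of the middle third. Lemma 2(ii) and property (a) give

$$EJ_x\ge cn^{1/2-2I-2\varepsilon}.\tag{4.11}$$

We next bound repeated visits. Condition on the history up to a good stop at $x$. Between consecutive stops at $x$, the particle makes exactly one trip on each side, and the two sides use independent coins. For the $k$th later stop at $x$ to occur and be good, each side must undergo $k$ trips without an exit and end in $\mathcal A$.

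Apply Lemma 2(i) to one side. Absence of an exit means that $Z_j$ has a first zero at some $j\le n$, which is impossible if $k>n$. Outside an event of probability smaller than any power of $n$, we have $|W_i'|\le\sqrt i\log n$ for all $i\le n$. By (b), the first zero then satisfies $j\ge k^2/\log^2n$. This forces $k\le\sqrt n\log n$.

It also forces the first $\lceil k^2/\log^2n\rceil$ arrows on this side to equal the fresh signs $\omega'$. Applying (c) on both sides, the expected number of good stops at $x$ from the present one onward is at most

$$2+C_\varepsilon\sum_{k\le\sqrt n\log n}(k^2/\log^2n)^{-2I}\le\mu:=n^{1/2-2I+\varepsilon}.$$

Here we used $I\le1/4$. Consequently,

$$EJ_x^2\le2\mu\,EJ_x.\tag{4.12}$$

For $V_1$, use the first pair in Lemma 4 and keep the first $\lceil4\mu\rceil$ good stops at each site. We have $\min(J,4\mu)\ge J-J^2/(4\mu)$. By (4.11) and (4.12), the resulting site sequence has

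$$E\nu\ge cn^{3/2-2I-2\varepsilon},\qquad\nu\le5\mu n.$$

Lemma 3 applies with $n=\lfloor T^{1/(7/2-2I+2\varepsilon)}\rfloor$. Since $\alpha=1/2-I$, it gives $V_1(T)\ge cn^{2-I-3\varepsilon}$. Letting $\varepsilon\to0$ yields the exponent $(2-I)/(7/2-2I)$. This is increasing in $I$ and equals $\theta_1$ at $I=1/(2\pi)$.

For $V_2$, use the second pair and keep only the first good stop at each site. By (4.11) and (4.12),

$$P(J_x\ge1)\ge(EJ_x)^2/EJ_x^2\ge cn^{-3\varepsilon}.$$

The resulting sequence has distinct sites, $\nu\le n$ and $E\nu\ge cn^{1-3\varepsilon}$. Lemma 3 with $n=\lfloor T^{1/3}/\log T\rfloor$ gives $V_2(T)\ge cn^{1-\alpha-4\varepsilon}/\log^3T$. Letting $\varepsilon\to0$ yields the exponent $(1-\alpha)/3=\theta_2$. ∎

## 5. Connections to sign preservation

In the sign-preservation game with reuse of Dagan et al. (2025), one player points at most $s$ times to an empty cell among $n$ cells. Each time, the other player may erase plus signs to its right and minus signs to its left, and must then put a sign in the cell. The first player maximizes and the second minimizes the number of signs left at the end. The value of the game is denoted by $\operatorname{opt}(n,s)$.

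By a recursive construction, Dai and Fishelson (2026) obtained $\operatorname{opt}(n,s)=O(n^{0.0083}s^{0.9575})$, and hence $\operatorname{opt}(n,n)=O(n^{0.966})$. The wall in Theorem 1 gives

$$\operatorname{opt}(n,s)\le6n^{1/4}s^{1/2},\qquad\text{so that}\qquad\operatorname{opt}(n,n)\le6n^{3/4}.\tag{5.1}$$

To see this, erase every sign that may be erased, and raise the indicated column until $a_xb_x\ge w^2$. Put a plus sign if $a_x\ge w$, and a minus sign otherwise. A surviving plus sign still has $a_x\ge w$ at the end, and a surviving minus sign still has $b_x\ge w$. By (3.1) and (3.3), at most $(8\sqrt n+sw^2)/w$ signs survive. Taking $w^2=8\sqrt n/s$ proves (5.1).

## 6. Discussion

Theorems 2 and 3 can be read as statements about sample size. For small $\epsilon$, the number of forecasts needed to guarantee $EK_1/T\le\epsilon$ lies between $\epsilon^{-2.37}$ and $\epsilon^{-2.45}$. The classical bound is $\epsilon^{-3}$, while a fixed bin of a reliability diagram can be estimated to accuracy $\epsilon$ from order $\epsilon^{-2}$ observations.

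The proof of Theorem 3 applies even if the forecaster is told $p_t$, so the extra cost does not come from ignorance of the actual probabilities. Conversely, the rule of Section 3.3 may announce values far from $p_t$ in its correction steps. A small reliability score therefore need not indicate accurate forecasts. This supports the proposal of Lai, Gross and Shen (2011) to assess forecasts by their loss relative to the actual probabilities.

Two problems remain. Theorem 1 is sharp up to a constant, but the bounds for $V_1$ and $V_2$ do not meet, and we do not claim that any of the four exponents is the true one. In addition, Theorem 2 relies on the minimax theorem, and we have not given an efficient implementation for a forecaster who does not see $p_t$.

## References

Bañuelos, R. and Smits, R. G. (1997). Brownian motion in cones. *Probab. Theory Related Fields* **108**.

Bramson, M. and Griffeath, D. (1991). Capture problems for coupled random walks. In *Random Walks, Brownian Motion, and Interacting Particle Systems*. Birkhäuser.

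Dagan, Y., Daskalakis, C., Fishelson, M., Golowich, N., Kleinberg, R. and Okoroafor, P. (2025). Breaking the $T^{2/3}$ barrier for sequential calibration. *STOC*. arXiv:2406.13668.

Dai, E. and Fishelson, M. (2026). Explicit asymptotic bounds for sequential calibration beyond $T^{2/3}$. arXiv:2610.07623.

Fishelson, M., Kleinberg, R., Okoroafor, P., Paes Leme, R., Schneider, J. and Teng, Y. (2025). Full swap regret and discretized calibration. *ALT*. arXiv:2502.09332.

Foster, D. P. and Hart, S. (2023). "Calibeating": Beating forecasters at their own game. *Theor. Econ.* **18**.

Foster, D. P. and Vohra, R. V. (1998). Asymptotic calibration. *Biometrika* **85**.

Hannan, J. (1957). Approximation to Bayes risk in repeated play. In *Contributions to the Theory of Games* **3**. Princeton Univ. Press.

Hart, S. (2022). Calibrated forecasts: The minimax proof. Preprint.

Helson, H. and Szegő, G. (1960). A problem in prediction theory. *Ann. Mat. Pura Appl.* **51**.

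Lai, T. L., Gross, S. T. and Shen, D. B. (2011). Evaluating probability forecasts. *Ann. Statist.* **39** 2356–2382.

Luo, H., Senapati, S. and Sharan, V. (2025). Simultaneous swap regret minimization via KL-calibration. Preprint.

Mallein, B. and Miłoś, P. (2018). Brownian motion and random walk above quenched random wall. *Ann. Inst. Henri Poincaré Probab. Stat.* **54**. arXiv:1507.08578.

Murphy, A. H. (1973). A new vector partition of the probability score. *J. Appl. Meteorol.* **12**.

Nelson, E. (1973). The free Markoff field. *J. Funct. Anal.* **12**.

Neveu, J. (1976). Sur l'espérance conditionnelle par rapport à un mouvement brownien. *Ann. Inst. H. Poincaré Sect. B* **12**.

Qiao, M. and Valiant, G. (2021). Stronger calibration lower bounds via sidestepping. *STOC*.

Spitzer, F. (1958). Some theorems concerning 2-dimensional Brownian motion. *Trans. Amer. Math. Soc.* **87**.

Tóth, B. (1995). The "true" self-avoiding walk with bond repulsion on $\mathbb Z$: Limit theorems. *Ann. Probab.* **23**.

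Tóth, B. and Werner, W. (1998). The true self-repelling motion. *Probab. Theory Related Fields* **111**.

Zhang, Z. (2026). Efficient sequential calibration with $O(T^{2/3-\epsilon})$ error bound. arXiv:2607.12928.
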